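# The Ekeland–Hofer and equivariant symplectic homology capacities agree, except for the first

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gutt and Ramos stated that the Ekeland–Hofer and Gutt–Hutchings capacities of a star-shaped domain in $\mathbb R^{2n}$ agree for every $k$. This cannot be proved at full strength, because it is false for $k=1$: we give an explicit counterexample in $\mathbb R^{12}$. We prove equality for all $k\ge2$, and the inequality $c_1^{EH}\le c_1^{GH}$. The proof replaces Hilbert space Morse homology and hybrid moduli spaces by truncation of Fourier series and the implicit function theorem.

## 1. Introduction

Symplectic capacities, introduced by Ekeland and Hofer [EH1], are numerical invariants that are monotone under symplectic embeddings and scale like area. A star-shaped domain $X\subset\mathbb R^{2n}=\mathbb C^n$ carries two sequences of them. The capacities $c_k^{EH}(X)$ of [EH2] are minimax values of the action functional. The capacities $c_k^{GH}(X)$ of [GH] come from $S^1$-equivariant symplectic homology with rational coefficients. Gutt and Hutchings conjectured that the sequences coincide.

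**Question 1.1.** For which $k$ is $c_k^{EH}(X)=c_k^{GH}(X)$ for all star-shaped $X$?

### 1.1 The main result

A *star-shaped domain* is a set $X=\{G\le1\}$, where $G$ is continuous, positively 2-homogeneous, and positive away from $0$. It is *nice* if $G$ is smooth away from $0$. In that case $\operatorname{Spec}$ denotes the set of periods of closed Reeb orbits on $\partial X$, including iterates.

The main theorem of [GR] asserts equality for all $k$. The correct answer is the following.

**Theorem 1.2.** For every star-shaped domain $X\subset\mathbb R^{2n}$,
$$c_k^{EH}(X)=c_k^{GH}(X)\quad\text{for all }k\ge2,\qquad c_1^{EH}(X)\le c_1^{GH}(X).$$

**Theorem 1.3.** For every $n\ge6$ there is a nice star-shaped domain $X\subset\mathbb R^{2n}$ with $c_1^{EH}(X)<c_1^{GH}(X)$.

We do not decide whether the first capacities can differ when $2\le n\le5$.

The argument of [GR] breaks at its Lemma 1.9. That lemma equates a finite Floer-theoretic number with the Fadell–Rabinowitz index of $\{\varepsilon\le\mathcal A_H\le c\}$. For small $\varepsilon$ this set contains a round sphere of $E^+$, so its index is infinite. We use no result of [GR].

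The closest work is by Li and Zhang [LZ, Theorem 1.26]. They announce, for a forthcoming article, the same dichotomy between $k=1$ and $k\ge2$ for $c_k^{EH}$ and their sheaf-theoretic capacities. Their inequality for $k=1$ is printed in the opposite direction, and the identification of their capacities with $c_k^{GH}$ rests on a conjecture. They also report that Gutt and Ramos have found a dynamically convex domain with $c_1^{EH}<c_1^{GH}$. We have seen neither that example nor the announced proof, and claim no priority for these phenomena. For convex domains, both sequences have been compared with Clarke's dual functional [BBLM, Ma].

### 1.2 The Ekeland–Hofer capacities

Let $E=H^{1/2}(S^1,\mathbb C^n)$ be the space of loops $x=\sum x_me^{2\pi imt}$ with norm
$$\|x\|^2=|x_0|^2+2\pi\sum|m||x_m|^2 .$$
The sign of the *mode* $m$ splits it as $E^-\oplus E^0\oplus E^+$. Let $S^+$ be the unit sphere of $E^+$, and put
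$$a(x)=\tfrac12\big(\|x^+\|^2-\|x^-\|^2\big),\qquad \mathcal A_H(x)=a(x)-\int_0^1H(x(t))\,dt .$$

The circle acts by time shift. All (co)homology is rational, and $u$ generates $H^2(BS^1)$. The index $\operatorname{ind}_{FR}(Y)$ of an invariant set is the least $j\ge0$ with $u^j=0$ in the Alexander–Spanier cohomology $H^*_{S^1}(Y)$. It is monotone under equivariant maps, and a closed invariant set has an invariant neighbourhood of the same index [FR].

The group $\Gamma$ consists of the equivariant homeomorphisms
$$h(x)=e^{\gamma^+(x)}x^++x^0+e^{\gamma^-(x)}x^-+K(x).$$
Here $\gamma^\pm$ are continuous, invariant and bounded on bounded sets, and $K$ is continuous, equivariant and compact. All three vanish on $\{a\le0\}$ and outside some ball. Set
$$\operatorname{ind}_{EH}(\xi)=\min_{h\in\Gamma}\operatorname{ind}_{FR}\big(\xi\cap h(S^+)\big),\qquad c_k(H)=\inf\big\{c\mid\operatorname{ind}_{EH}\{\mathcal A_H\le c\}\ge k\big\}.$$
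Then $c_k^{EH}(X)$ is the infimum of $c_k(H)$ over smooth $H\ge0$ that vanish near $X$ and equal $\beta|x|^2$ at infinity, with $\beta\notin\pi\mathbb Z$. It is monotone under inclusion, conformal, and invariant under linear symplectic maps [EH2].

These are the original conventions. The summary in [GR] shifts $\operatorname{ind}_{FR}$ by one and writes $\mathcal A_H$ for $a$ in the definition of $\Gamma$; we read both as misprints. Shrinking $\Gamma$ can only lower $c_1^{EH}$, so it does not affect Theorem 1.3.

The number $c_k(H)$ makes sense for all continuous $H$ of at most quadratic growth. It is nonincreasing in $H$ and 1-Lipschitz in the sup norm. If such an $H$ is nonpositive on $X$, then $H-\delta$ lies below an allowed Hamiltonian for each $\delta>0$. Hence
$$c_k^{EH}(X)\le c_k(H)\qquad\text{whenever }H|_X\le0. \tag{1.1}$$

### 1.3 The equivariant symplectic homology capacities

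For nice nondegenerate $X$, let $\imath_L:CH^L(X)\to CH(X)$ be the natural map from filtered to full positive $S^1$-equivariant symplectic homology. By [GH, Remark 4.8], $c_k^{GH}(X)$ is the infimum of the $L$ for which $\imath_L\ne0$ in degree $n-1+2k$.

**Proposition 1.4** ([GH, Theorem 1.1]). The numbers $c_k^{GH}$ are finite, monotone and conformal. If $X$ is nice and nondegenerate, then $c_k^{GH}(X)$ is the action of a closed Reeb orbit of Conley–Zehnder index $n-1+2k$.

Monotonicity and conformality make both sequences continuous under uniform convergence of $G$ on the unit sphere. So for Theorem 1.2 we may assume that $X$ is nice and nondegenerate. Then $\operatorname{Spec}$ is discrete and $\nabla G$ is globally Lipschitz.

### 1.4 The idea of the proof

Put $\Phi_L=\mathcal A_{LG}$, a 2-homogeneous functional. Given integers $N_\pm$, let $V$ be spanned by the modes $-N_-\le m\le0$ and $W$ by the modes $1\le m\le N_+$. Define
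$$\Sigma_L=\{y\in V\oplus W\mid\|y\|=1,\ \Phi_L(y)<0\}.$$
This set contains the unit sphere $S(V)$. Let $\theta\in H_{S^1}^{\dim V}(\Sigma_L,S(V))$ be the pullback of the Thom class of $(V,V\setminus0)$ by the projection $P_V$. Dimensions are real.

**Theorem 1.5.** Let $k\ge1$ and $0<L\notin\operatorname{Spec}$. There is $N_0$ such that, for all $N_\pm\ge N_0$,
$$c_k^{GH}(X)<L\iff u^{k-1}\theta\ne0 .$$

Theorem 1.2 follows from the next two lemmas by letting $L\notin\operatorname{Spec}$ tend to $c_k^{GH}(X)$.

**Lemma 1.6.** If $k\ge1$, $L\notin\operatorname{Spec}$ and $c_k^{GH}(X)<L$, then $c_k^{EH}(X)\le L$.

**Lemma 1.7.** If $k\ge2$, $L\notin\operatorname{Spec}$ and $0<L<c_k^{GH}(X)$, then $c_k^{EH}(X)\ge L$.

The first lemma says that a homological intersection cannot be removed. The second needs a converse, and torsion obstructs it. For $k\ge2$ there are $k-1$ spare complex coordinates, and raising them to high powers kills the torsion. For $k=1$ there are none, and the Hopf map gives a counterexample.

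Several ideas are borrowed:

- Finite-dimensional reduction of the action goes back to [CZ], and to [V1] in the equivariant star-shaped setting.
- Matching Floer trajectories with truncated ones by the implicit function theorem follows the strategy of [LM] in Seiberg–Witten theory. It replaces the hybrid curves of [He, AK, GR].
- Lemma 1.6 adapts the intersection arguments of [FHR, EH2].
- The shears in Lemma 1.7 are a form of Klee's trick [Kl].
- The Hopf map is used as a stable invariant, as in [BF].

### 1.5 Organization of the paper

Section 2 deduces the two lemmas from Theorem 1.5. Section 3 fixes the Floer complex, and Section 4 proves Theorem 1.5. Section 5 proves Theorem 1.3, using only Section 2.1 and the published facts recalled above.

## 2. Proofs of the lemmas

### 2.1 Two facts about $\Gamma$

**Lemma 2.1.** Let $\alpha^+(x)x^++\alpha^-(x)x^-+K(x)$ be an equivariant vector field, with $\alpha^\pm$ and $K$ Lipschitz on bounded sets and $K$ compact. Let $h\in\Gamma$. Suppose that its nonconstant flow lines starting on $h(S^+)$ stay, up to time $T$, in a bounded subset of $\{a\ge\delta\}$, where $\delta>0$. Then the time-$T$ image of $h(S^+)$ equals $h'(S^+)$ for some $h'\in\Gamma$.

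*Proof.* Multiply the field by cutoff functions of $a(x)$ and $\|x\|$. We can make it vanish on $\{a\le0\}$ and outside a ball without changing these flow lines. Variation of constants then shows that its flow lies in $\Gamma$, as in [HZ, Lemma 3.7]. ∎

**Lemma 2.2.** Fix $N_+$ and $h\in\Gamma$. Let $\xi\subset E^-\oplus E^0\oplus W$ be closed, and let $O$ be an open set containing $\xi\cap h^{-1}(S^+)$. If $N_-$ is large, then $O$ contains every $x\in\xi\cap(V\oplus W)$ with $P_Vh(x)=0$ and $\|h(x)\|=1$.

*Proof.* Take a sequence of such points outside $O$, with $N_-\to\infty$. It is bounded, since $h$ is the identity outside a ball. The components $x^-=-e^{-\gamma^-(x)}P_VK(x)^-$ form a precompact set, and the other components lie in a fixed finite-dimensional space. A subsequence therefore converges. Its limit lies in $\xi\cap h^{-1}(S^+)$ but not in $O$, a contradiction. ∎

### 2.2 Lemma 1.6

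Fix $N_+=N_0$ and let $\xi=\{x\in E^-\oplus E^0\oplus W\mid\Phi_L(x)\le0\}$. We have $\mathcal A_{L(G-1)}\le L$ on $\xi$. By (1.1), it suffices to show that $\operatorname{ind}_{EH}(\xi)\ge k$.

Suppose not. Then for some $h\in\Gamma$ the class $u^{k-1}$ vanishes on an invariant open neighbourhood $O$ of $\xi\cap h^{-1}(S^+)$. Take $N_-\ge N_0$ as in Lemma 2.2. Choose $\rho>1$ with $h(x)=x$ for $\|x\|\ge\rho$, and define
$$F:\Sigma_L\times[0,\rho]\to V\times\mathbb R,\qquad F(y,r)=\big(P_Vh(ry),\ \|h(ry)\|-1\big).$$

On $\partial=(S(V)\times[0,\rho])\cup(\Sigma_L\times\{0,\rho\})$ we have $F=(rP_Vy,r-1)$. So the linear homotopy from $F$ to $(P_Vy,r-1)$ has no zero on $\partial$. Consequently $F$ pulls the Thom class of $V\times\mathbb R$ back to the suspension $\sigma$ of $\theta$. Theorem 1.5 gives $u^{k-1}\sigma\ne0$.

However, $\sigma$ lifts to cohomology relative to $\{F\ne0\}$, and $u^{k-1}$ lifts to cohomology relative to $\{ry\in O\}$. These two open sets cover $\Sigma_L\times[0,\rho]$ by Lemma 2.2. Hence $u^{k-1}\sigma=0$, a contradiction. ∎

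### 2.3 Lemma 1.7

Choose $L<L'<L''<c_k^{GH}(X)$ with $L''\notin\operatorname{Spec}$, and take $N_-=N_+=N$. Let $Z\subset E^+$ be the closed span of the modes $m>N$. We write $y=(v,w)\in V\oplus W$ and $z\in Z$.

Since $\nabla G$ is Lipschitz, $LG(y+z)\le L'G(y)+C|z|^2$ pointwise. Also $\|z\|_{L^2}^2\le\|z\|^2/2\pi N$. So for large $N$,
$$\Phi_L(y+z)\ge\Phi_{L'}(y)+\tfrac14\|z\|^2. \tag{2.1}$$

#### Step 1: the fixed sets

A superscript $m$ denotes the fixed set of $\mathbb Z_m\subset S^1$. Let $\theta_m$ be the analogue of $\theta$ for the pair $(\Sigma_{L''}^m,S(V^m))$. We claim that, for large $N$,
$$u^{k-1}\theta_m=0\qquad\text{for all }m\le N. \tag{2.2}$$

The fixed loops have the form $y(mt)$, and $\Phi_{L''}(y(m\,\cdot))=m\Phi_{L''/m}(y)$. So, after radial projection, our pair is $(\Sigma_{L''/m},S(V))$ for the truncation $\lfloor N/m\rfloor$. The circle acts through an $m$-fold cover, which does not affect rational cohomology.

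Choose $m_0$ with $L''G(x)<m_0\pi|x|^2$ for $x\ne0$. If $m\ge m_0$, then $\Phi_{L''/m}>0$ on $E^+\setminus0$. So $P_V$ has no zero on $\Sigma_{L''/m}$, and $\theta_m=0$.

For $m<m_0$, take $N\ge m_0N_0$, where $N_0$ belongs to $L''$. Then (2.2) follows from Theorem 1.5 and the inclusion $\Sigma_{L''/m}\subset\Sigma_{L''}$. We now fix $N$.

#### Step 2: an equivariant map

Let $\Omega=\{y\mid a(y)\le\epsilon\|y\|^2\}$, and let $B_0$ be its intersection with the unit sphere. For small $\epsilon>0$, $B_0$ is a smooth compact domain in $\Sigma_{L'}$. It retracts equivariantly onto $S(V)$ by shrinking $w$.

Choose a smooth compact invariant domain $B\subset\Sigma_{L''}$ whose interior contains all unit vectors with $\Phi_{L'}\le0$. By equivariant triangulation [Il], $B$ is obtained from $B_0$ by attaching finitely many cells $S^1/\mathbb Z_m\times D^j$. Here $m\le N$, because $w\ne0$ outside $B_0$.

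Let $T_D$ be $\mathbb C^{k-1}$ with the circle action of weight $D$, and let $Y_D=(V\oplus T_D)\setminus0$.

**Claim.** For some $D\geq1$, the map $(P_V,0)$ on $B_0$ extends to an equivariant map $B\to Y_D$.

Let $Y$ be the mapping telescope of $Y_{N!}\to Y_{(N+1)!}\to\cdots$, where $Y_{j!}\to Y_{(j+1)!}$ raises each coordinate of $T$ to the power $j+1$. These maps fix $V\setminus0$, and a compact set lies in a finite part of the telescope. So it suffices to extend with values in $Y$.

For $m\le N$, the space $Y^m$ is a telescope of spheres of odd dimension
$$d_m=\dim V^m+2k-3,$$
joined by maps of degrees $(j+1)^{k-1}$. **Because $k\ge2$**, this telescope is the rationalized sphere. By Serre's finiteness theorem [Se], it is a $K(\mathbb Q,d_m)$.

We extend over the cells with stabilizer $\mathbb Z_m$, for $m=N,N-1,\dots,1$ in turn. At stage $m$ the map is given on
$$B^m_>=B_0^m\cup\bigcup_{m\mid m',\ m'>m}B^{m'},$$
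and $S^1/\mathbb Z_m$ acts freely on $B^m\setminus B^m_>$. Obstruction theory [tD, II.3] gives a single obstruction, lying in
$$H^{d_m+1}(B^m/S^1,B^m_>/S^1;\mathbb Q)=H^{d_m+1}_{S^1}(B^m,B^m_>).$$

This is the primary obstruction to a nowhere zero section. Up to a nonzero factor, it is therefore the Euler class of $V^m\oplus T_D$ relative to the section already built. Its image in $H_{S^1}^{d_m+1}(B^m,B_0^m)$ is the Euler class relative to $(P_V,0)$. That class is $\pm D^{k-1}u^{k-1}\theta_m$, which vanishes by (2.2).

Passing to this image is injective. Indeed, for $m'\ge2m$,
$$\dim B^{m'}\le2n\big(2\lfloor N/m'\rfloor+1\big)-1\le\dim V^m-1<d_m .$$
The rational equivariant cohomology of a cell $S^1/\mathbb Z_{m'}\times(D^j,\partial D^j)$ lies in degree $j$, so $H^{d_m}_{S^1}(B^m_>,B_0^m)=0$. The obstruction therefore vanishes, which proves the claim.

Now extend the map to the whole unit sphere, allowing zeros outside $B$. Smooth it, average it over the circle, and extend it homogeneously. We obtain equivariant, positively 1-homogeneous maps $d:V\oplus W\to V$ and $g:V\oplus W\to T_D$, smooth away from $0$, with
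$$d=0\ \text{ on }\Omega,\qquad \big(v+d(y),\,g(y)\big)\ne0\ \text{ on }B. \tag{2.3}$$

#### Step 3: a sphere

We construct $h\in\Gamma$ such that
$$\operatorname{ind}_{FR}\big(h(S^+)\cap\{\Phi_L\le L+1\}\big)\le k-1. \tag{2.4}$$
The idea is to store $d(y)$ in unused modes and then read it back.

Let $w_i$ be the complex coordinates of $W$, with modes $l_i>0$. Let $v_j$ be those of $V$, with modes $-m_j\le0$. Choose positive integers $p_{ij}$ such that the numbers $p_{ij}l_i+m_j$ are distinct and larger than $N$. Let $z_{ij}$ be a coordinate of $Z$ with that mode. The formula
$$(b_wz)_j=\sum_iw_i^{p_{ij}}\,\overline{z_{ij}}$$
defines an equivariant family of real linear maps $b_w:Z\to V$, surjective for $w\ne0$.

Take a cutoff $\beta$ equal to $1$ on $[\frac12,1]$ and supported in $[\frac14,2]$, and put
$$\iota(y)=\beta(\|w\|)\,b_w^*(b_wb_w^*)^{-1}d(y).$$
Since $d$ vanishes on $\Omega$, the map $\iota$ is smooth and compactly supported. It is equivariant and has finite-dimensional range. After multiplying $b$ by a large constant, we have
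$$\|\iota\|\le\tfrac12,\qquad b_w\iota(y)=d(y)\ \text{ for }\tfrac12\le\|w\|\le1 .$$

For $(w,\zeta)\in S^+\subset W\oplus Z$, set $v=-b_w\zeta$ and $y=(v,w)$. Given a large $\lambda$, move this point successively along the three paths
$$(0,w,\lambda^\tau\zeta),\qquad(\tau v,w,\lambda\zeta),\qquad\big(v,w,\lambda(\zeta-\tau\iota(y))\big),\qquad 0\le\tau\le1 .$$
They are flow lines of $(0,0,z\log\lambda)$, $(-b_wz/\lambda,0,0)$ and $(0,0,-\lambda\iota(y))$. These fields have the form required in Lemma 2.1. On the first two paths, $a\ge\frac12$ once $\lambda$ is large.

On the third path, write $z$ for the last component. The vector $y$ is bounded independently of $\lambda$. By (2.1), there is $C_1$, independent of $\lambda$, such that $\|z\|\ge C_1$ implies $a\ge\Phi_L\ge1$.

If instead $\|z\|\le C_1$, then $\zeta=\tau\iota(y)+O(1/\lambda)$. For large $\lambda$ this gives
$$\|w\|\ge\tfrac12,\qquad v+\tau d(y)=O(1/\lambda). \tag{2.5}$$
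On $\Omega$ we have $d=0$ and $\|w\|\le C\|v\|$, so (2.5) forces $y\notin\Omega$. Thus $a\ge\epsilon/4$. By Lemma 2.1, the endpoints form a sphere $h(S^+)$ with $h\in\Gamma$.

Consider an endpoint with $g(y)=0$ and $\|z\|\le C_1$. By (2.3) and (2.5), $y/\|y\|\notin B$ when $\lambda$ is large. Outside $B$, the function $\Phi_{L'}$ has a positive lower bound on the unit sphere. By (2.1), $\Phi_L$ therefore has a positive lower bound on all of $h(S^+)\cap\{g=0\}$.

Finally, dilate the sphere using Lemma 2.1 until this bound exceeds $L+1$. Then $g$ maps the set in (2.4) equivariantly to $T_D\setminus0$, which has index $k-1$. This proves (2.4).

#### Step 4: arbitrary Hamiltonians

Suppose that $c_k^{EH}(X)<L$. Then $c_k(\varphi\circ G)<L$ for some smooth convex function $\varphi$ of the following shape. It vanishes on $[0,1]$, its slope then increases strictly to a value $L_\infty>L$ outside $\operatorname{Spec}$, and afterwards it is linear.

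Let $\varphi'(r_0)=L$. Insert into the graph at $r_0$ a segment of slope $L$ and horizontal length $R$. Call the result $\varphi_R$, and put $H_R=\varphi_R\circ G$. Then $c_k(H_R)$ is continuous in $R\ge0$.

The gradient of $H_R$ is Lipschitz. Since $L_\infty\notin\operatorname{Spec}$, the functional $\mathcal A_{H_R}$ satisfies the Palais–Smale condition: an unbounded Palais–Smale sequence would, after normalization, subconverge to a nonzero critical point of $\Phi_{L_\infty}$.

Hence $c=c_k(H_R)$ is a critical value whenever it is positive, by the usual deformation argument [EH2]. Indeed, otherwise take a sphere that meets $\{\mathcal A_{H_R}\le c-\delta\}$ in a set of index less than $k$. Push it up by the gradient flow, cut off below the level $c/2$. For small $\delta$, Lemma 2.1 gives a sphere with the same property at the level $c+\delta$, contradicting the definition of $c$.

The nonzero critical values are the numbers $r\varphi_R'(r)-\varphi_R(r)$ with $\varphi_R'(r)\in\operatorname{Spec}$. By convexity, those with $r\ge r_0$ are at least $r_0L-\varphi(r_0)\ge L$. The others form a finite set independent of $R$. By continuity, $c_k(H_R)<L$ for all $R$.

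On the other hand, $H_R\le LG+L_\infty G^2/R$. The sphere of Step 3 is bounded in $E$, hence in $L^4$. So on this sphere $\mathcal A_{H_R}\ge\Phi_L-1$ for large $R$. Then (2.4) gives $c_k(H_R)\ge L$, a contradiction. ∎

## 3. Equivariant symplectic homology

We recall the Floer complex of [V2, BO, GH], with convenient data. Fix $k$ and $0<L\notin\operatorname{Spec}$.

Choose a smooth Hamiltonian $H^0\ge0$ as follows. On $X$ it is $C^2$-small, and its only critical point is a nondegenerate minimum $H^0(0)=0$. Outside $X$ it is a convex increasing function of $G$, equal to $LG$ plus a constant at infinity.

Its nonconstant 1-periodic orbits have positive action, and $H^0\le\frac\pi2|x|^2+C|x|^4$. So there are $r,c>0$ with these properties:

- All nonconstant orbits have action at least $2c$.
- $\mathcal A_{H^0}\ge0$ on the ball of radius $r$ in $E^+$.
- $\mathcal A_{H^0}\ge2c$ on the boundary of that ball.

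Fix a large $M$, and let $f(\eta)=\sum j|\eta_j|^2$ on $S^{2M+1}$. Let $H(t,x,\eta)$ be a small, compactly supported, $S^1$-invariant perturbation of $H^0$. Near the $j$-th critical circle of $f$, we take it to depend on $\eta$ only through $\arg\eta_j$. With $\mathsf A=-i\partial_t$, the Floer equation for the standard complex structure is
$$\partial_sx+\mathsf Ax=\nabla H(t,x,\eta),\qquad\dot\eta=-\nabla f(\eta). \tag{3.1}$$

Fix $0<\kappa<c/2M$ and put $\Lambda(x,\eta)=\mathcal A_{H(\cdot,\cdot,\eta)}(x)+\kappa f(\eta)$. If the perturbation is small enough, then $|\Lambda-\mathcal A_{H^0}|<c$, and along solutions
$$\frac{d\Lambda}{ds}\le-\|\partial_sx\|_{L^2}^2-\frac\kappa2|\nabla f|^2. \tag{3.2}$$

For a generic perturbation, the rest points are nondegenerate modulo $S^1$ and all connecting trajectories are regular. For constant $\eta$, this is transversality by perturbing the Hamiltonian with the complex structure fixed [FHS, Theorem 5.1]. For nonconstant $\eta$, the map from $(s,t)$ to the $S^1$-orbit of $(t,\eta(s))$ is an embedding. Perturbations away from the critical circles can thus be localized in $(s,t)$, and the Sard–Smale argument applies.

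Let $CF$ be the resulting complex over $\mathbb Q$. Its generators are the circles of rest points, graded by $\operatorname{CZ}(x)+2j$. The subcomplex $CF^{<c}$ defined by $\Lambda<c$ has one generator in each degree $n,n+2,\dots,n+2M$.

We use two standard facts.

1. The standard complex structure gives the same homology as those cylindrical at infinity. The continuation argument applies because, for Hamiltonians nonresonant at infinity with vector field of linear growth, energy bounds give $C^0$ bounds for every uniformly bounded family of compatible almost complex structures [AK]. See [Ma] for the parametrized setting.
2. For large $M$, the quotient $CF/CF^{<c}$ computes $CH^L(X)$ in degrees at most $n+2k$. Its connecting homomorphism is $\delta\imath_L$, where $\delta:CH(X)\to H_*(X,\partial X)\otimes H_*(BS^1)$ is an isomorphism for star-shaped $X$ [V2, GH].

By Section 1.3 and the exact sequence of the pair, it follows that
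$$c_k^{GH}(X)<L\iff H_{n+2k-2}(CF^{<c})\to H_{n+2k-2}(CF)\ \text{ is zero}. \tag{3.3}$$

## 4. The isomorphism

Let $P$ be the $L^2$-orthogonal projection onto $V\oplus W$, and let $N=\min(N_-,N_+)$. Consider
$$\partial_sx+\mathsf Ax=P\nabla H(t,x,\eta),\qquad\dot\eta=-\nabla f(\eta). \tag{4.1}$$
We allow $P=I$, which gives (3.1).

A bounded solution has $(I-P)x=0$, because each discarded mode solves $\dot x_m=-2\pi mx_m$ with $m\ne0$. For finite $N_\pm$, the bounded solutions are thus the bounded orbits of a flow, which descends to the finite-dimensional manifold
$$\mathcal E=(V\oplus W)\times_{S^1}S^{2M+1}.$$
Inequality (3.2) still holds, so this is a negative pseudo-gradient flow for $\Lambda$.

**Proposition 4.1.** For large $N$, this flow has nondegenerate rest points and is Morse–Smale for index differences at most one. Its Morse complex is isomorphic to $CF$, with degrees raised by $\dim V-n$. The subcomplex below the level $c$ corresponds to $CF^{<c}$.

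### 4.1 Compactness

There are $\epsilon,C>0$ such that, for all large $N$ (including $P=I$) and all $x\in H^1(S^1)$,
$$\|\mathsf Ax-P\nabla H(\cdot,x,\eta)\|_{L^2}\ge\epsilon\|x\|_{L^2}-C. \tag{4.2}$$
Since $\nabla H-L\nabla G$ is bounded, it suffices to prove this with $LG$ in place of $H$ and $C=0$. If that failed, we would have $L^2$-unit vectors $x_\nu$ and projections $P_\nu\to I$ with $\mathsf Ax_\nu-LP_\nu\nabla G(x_\nu)\to0$. The $x_\nu$ are bounded in $H^1$, so they subconverge in $L^2$ to a nonzero solution of $\mathsf Ax=L\nabla G(x)$. This contradicts $L\notin\operatorname{Spec}$.

Estimate (4.2) gives the Palais–Smale condition on $\mathcal E$. It also bounds the rest points in $H^1$, uniformly in $N$. By (3.2), connecting trajectories then satisfy a uniform bound $\int\|\partial_sx\|_{L^2}^2\,ds\le C'$.

So every unit interval contains an $s$ with $\|\partial_sx(s)\|_{L^2}^2\le C'$, and at that time (4.2) bounds $\|x(s)\|_{L^2}$. On such an interval $x$ varies by at most $\sqrt{C'}$ in $L^2$. Hence $\sup_s\|x(s)\|_{L^2}$ is uniformly bounded.

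Let $\mathcal R=(\partial_s+\mathsf A+\pi)^{-1}$. On the mode $m$, it is convolution with $\pm e^{-(2m+1)\pi s}$, restricted to the half-line on which this function decays. For bounded $x$, the first equation of (4.1) is equivalent to
$$\mathcal F_P(x,\eta):=x-\mathcal R\big(P\nabla H(\cdot,x,\eta)+\pi x\big)=0. \tag{4.3}$$

The kernel of $\mathcal R$ has norm at most $C|s|^{-3/4}e^{-|s|}$ as a map $H^\sigma\to H^{\sigma+3/4}$. Composition with the Lipschitz map $\nabla H$ preserves boundedness in $H^\sigma$ for $0\le\sigma\le1$. Applying (4.3) twice therefore bounds $x(s)$ in $H^{3/2}$, and then (4.1) bounds $\partial_sx(s)$ in $H^{1/2}$.

By Arzelà–Ascoli, the connecting trajectories for all large $N$ form a precompact set in $C^0_{loc}(\mathbb R,H^1)$. If $P\to I$, their limits solve (3.1).

### 4.2 Bijection

Let $\mathcal B$ be the Banach space of bounded continuous paths $\mathbb R\to H^1(S^1,\mathbb C^n)$. Let $\eta$ range over the finite-dimensional manifold of gradient lines between two given critical circles. We remove the circle symmetry by fixing $\eta(-\infty)$.

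The map $\mathcal F_P$ is smooth with values in $\mathcal B$. The kernel of $\mathcal R(I-P)$ has norm at most $e^{-2\pi N|s|}$ on $H^1$, so $\mathcal R(I-P)$ has norm $O(1/N)$ on $\mathcal B$. Therefore
$$\mathcal F_P\to\mathcal F_I\quad\text{in }C^1\text{ on bounded sets, as }N\to\infty. \tag{4.4}$$

*Rest points.* Apply (4.4) to constant paths. The implicit function theorem gives exactly one rest point of (4.1) near each rest point of (3.1), and it is nondegenerate. By compactness there are no others for large $N$. The values of $\Lambda$ at these points converge, so the level $c$ separates the same generators on both sides.

A difference of Morse indices is the Fredholm index of a linearized operator; the discarded modes contribute an invertible block. This operator is close in norm to the Floer operator, so it has the same index. The orbit near the origin has Morse index $\dim V$ in its fibre and Conley–Zehnder index $n$. This gives the degree shift.

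*Every trajectory persists.* There are finitely many Floer trajectories of index one, up to translation and the circle action. Their limits are nondegenerate, so the linearization on $\mathcal B$ has the same kernel and cokernel as on the usual Sobolev spaces.

Fix the translation by a hyperplane transverse to the trajectory at $s=0$. The linearization is then invertible. By (4.4), for large $N$ there is exactly one solution of (4.1) in a fixed $\mathcal B$-neighbourhood of the trajectory on this slice, and that solution is regular. It joins the corresponding rest points.

*No other trajectory appears.* Take nonconstant solutions with $N\to\infty$ joining two fixed generators whose degrees differ by at most one. By Section 4.1 and (3.2), a subsequence converges to a broken Floer trajectory. By regularity, each piece lowers the degree by at least one. So the difference is one, and there is just one piece.

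After translation, the convergence is uniform on $\mathbb R$. Otherwise the solutions would leave a fixed small neighbourhood of a limiting rest point at times tending to $\pm\infty$, and translating to those times would produce a second piece. So for large $N$ our solutions are among those already constructed.

*Signs.* In both complexes, signs are obtained by orienting determinant lines of linearized operators compatibly with linear gluing [FH; Sc, Appendix B]. Interpolating from $I$ to $P$, and between corresponding trajectories, joins the finitely many operators involved through Fredholm operators. Linear gluing is continuous in such families. The invertible block of discarded modes contributes no sign, and the factor coming from $\eta$ is the same on both sides. So the signs agree once the orientations of the generators are transported.

This proves Proposition 4.1. ∎

### 4.3 Proof of Theorem 1.5

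Write $E_N=V\oplus W$, $\mathcal C=\{\Phi_L<0\}\subset E_N$, and $j_0=\dim V+2k-2$. For an invariant set $A$, write $A_M=A\times_{S^1}S^{2M+1}$.

The Morse complex computes the homology of sublevel pairs; transversality for index differences at most one suffices for this [AM]. By Proposition 4.1, for large $b$ the map in (3.3) is
$$H_{j_0}\big(\{\Lambda<c\},\{\Lambda<-b\}\big)\to H_{j_0}\big(\mathcal E,\{\Lambda<-b\}\big). \tag{4.5}$$

*The target.* We have $|\Lambda-\Phi_L|\le C_0$ for some constant $C_0$, so the very negative sublevel sets of the two functions are interleaved. Those of $\Lambda$ are homotopy equivalent to each other by the flow. Those of $\Phi_L$ are homotopy equivalent to $\mathcal C$ by scaling. The target is therefore $H_{j_0}(\mathcal E,\mathcal C_M)$.

*The source.* Let $D_r\subset W$ be the closed disc of radius $r$, and let $V'=V\cap\{\Phi_L<-b-C_0\}$. Since $\mathcal A_{H^0}\le0$ on $V$, the choice of $r$ and $c$ gives inclusions
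$$(V,V')_M\subset\big(\{\Lambda<c\},\{\Lambda<-b\}\big)\subset(E_N\setminus\partial D_r,\ E_N\setminus D_r)_M .$$
The composite induces an isomorphism in homology, by the Thom isomorphism for the open disc. So the first inclusion is injective in homology. In degree $j_0$ both of its groups have rank one, so it is an isomorphism. Thus (4.5) is the map
$$H_{j_0}\big((V,V\setminus0)_M\big)\to H_{j_0}\big((E_N,\mathcal C)_M\big).$$

*Removing $M$.* The Hessian of $H$ is bounded, so the action has negative definite Hessian on all sufficiently negative modes. In a fibre over a critical circle, all Morse indices are therefore at least $\dim V-e$, with $e$ independent of $N_\pm$ and $M$. Morse theory in that fibre gives $H_j(E_N,\mathcal C)=0$ for $j<\dim V-e$.

The space $\mathbb CP^\infty$ is obtained from $\mathbb CP^M$ by attaching cells of dimension at least $2M+2$. So if we chose $2M\ge e+2k$, the last map equals its counterpart in $S^1$-equivariant homology.

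Dualizing, we find that $c_k^{GH}(X)<L$ exactly when the first map of the exact sequence
$$H^{j_0}_{S^1}(E_N,\mathcal C)\to H^{j_0}_{S^1}(E_N,V\setminus0)\to H^{j_0}_{S^1}(\mathcal C,V\setminus0)$$
is zero. The middle group is spanned by $u^{k-1}$ times the Thom class. This generator maps to $u^{k-1}\theta$ under the radial equivalence $(\mathcal C,V\setminus0)\simeq(\Sigma_L,S(V))$. So the first map is zero if and only if $u^{k-1}\theta\ne0$. ∎

## 5. The counterexample

### 5.1 The domain

Use coordinates $(z_0,z,p+iq)\in\mathbb C\times\mathbb C^2\times\mathbb C^3$, and write $r=|p|$. Let
$$\mu(z)=\pi\big(|z_1|^2-|z_2|^2,\ 2z_1\bar z_2\big)\in\mathbb R\times\mathbb C=\mathbb R^3 .$$
This is the cone on the Hopf map, and $|\mu(z)|=\pi|z|^2$. The Hermitian form $\langle p,\mu(z)\rangle$ has eigenvalues $\pm\pi r$.

Put $\psi(r)=-r^2+\chi(r)$, where $\chi\ge0$ is a large multiple of a smooth convex function vanishing exactly on $[0,\frac18]$. For a large enough multiple, the following hold on $[0,\frac14]$:

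- $\psi\ge-r^2$, $\psi'\ge-\frac12$, and $\psi(\frac14)>1$.
- If $\psi'(r)>0$, then $r>\frac18$.
- If $r>0$ and $\psi(r)\ge0$, then $\psi'(r)>1$.

The last property holds because the first positive zero $r_1$ of $\psi$ tends to $\frac18$ as the multiple grows, while $\chi'(r_1)\ge r_1^2/(r_1-\frac18)$.

Define
$$Q_p(z_0,z)=\pi|z_0|^2+\tfrac98\pi|z|^2+\langle p,\mu(z)\rangle,\qquad F_\epsilon=Q_p+\psi(r)+\epsilon|q|^2,$$
$$X_\epsilon=\{r\le\tfrac14,\ F_\epsilon\le1\}.$$
We have $Q_p+\langle p,\mu\rangle\ge0$, and $r\psi'-\psi\ge-r^2$ by convexity of $\chi$. So on $F_\epsilon=1$, for every $\epsilon\ge0$,
$$\tfrac12\langle x,\nabla F_\epsilon\rangle=Q_p+\tfrac12\langle p,\mu\rangle+\tfrac12r\psi'+\epsilon|q|^2\ge\tfrac12(1-\psi+r\psi')\ge\tfrac14. \tag{5.1}$$
Hence $X_\epsilon$ is a nice star-shaped domain for $\epsilon>0$.

### 5.2 The Gutt–Hutchings capacity

**Lemma 5.1.** If $\epsilon>0$ is small, then $c_1^{GH}(X_\epsilon)>1$.

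*Proof.* We parametrize closed characteristics by the flow $\dot x=i\nabla F_\epsilon$. The coordinate $z_0$ rotates with frequency $1$, the equation for $z$ is linear, and
$$\dot p=-2\epsilon q,\qquad\dot q=\mu(z)+\nabla_p\psi .$$
The action is the time integral of (5.1), so an orbit of action at most $1$ has period $T\le4$. The circle $\gamma=\{\pi|z_0|^2=1,\ z=p=q=0\}$ has action $1$. We show that it is the only orbit of action at most $1$.

*The case $\epsilon=0$.* Here $p$ is constant, and the action is $TQ_p=T(1-\psi(r))$. Suppose it is at most $1$ and $r>0$.

Split $z=z_++z_-$ along the eigenlines of $\langle p,\mu\rangle$, and put $J_\pm=\pi|z_\pm|^2$. These components rotate with frequencies $\frac98\pm r$. Each nonzero component makes at least one full turn, so $J_++J_-\le1$. Since $q$ is periodic, the component of $\dot q$ along $p$ gives
$$\psi'(r)=J_--J_+ .$$
Thus $\psi'(r)\le1$, which implies $\psi(r)<0$. Consequently $Q_p>1$ and $T<1$.

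It follows that $z_0=0$. Moreover $z_+$ and $z_-$ cannot both be nonzero, since then $2rT$ would be a positive integer. Both remaining cases contradict $Q_p>1$:

- If only $z_+\ne0$, then $Q_p=-(\frac98+r)\psi'(r)\le\frac{11}{16}$.
- If only $z_-\ne0$, then $\psi'(r)>0$, so $r>\frac18$ and $Q_p=(\frac98-r)J_-\le1$.

Hence $p=0$. Then $\dot q=\mu(z)$ is constant, so $z=0$, $\pi|z_0|^2=1$ and $T=1$.

*The case of small $\epsilon>0$.* Take orbits of action at most $1$ with $\epsilon\to0$. On each, $q$ has mean zero and bounded derivative, so the orbits are uniformly bounded. Their periods are bounded away from $0$, since $\nabla F_0\ne0$ on $F_0=1$. A subsequence therefore converges to an orbit of the kind just found.

So eventually $z_0\ne0$, $T=1$, and $p$ is uniformly small. The monodromy of the linear equation for $z$ is then close to $e^{2\pi i\cdot9/8}I$, which forces $z\equiv0$. The remaining system $\dot p=-2\epsilon q$, $\dot q=-2p$ is hyperbolic, which forces $p\equiv q\equiv0$. So the orbit is $\gamma$.

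*Parity.* The linearized return map $\Pi$ of $\gamma$ consists of two rotations by $\pi/4$ and three hyperbolic blocks with eigenvalues $e^{\pm2\sqrt\epsilon}$. Hence $\det(I-\Pi)<0$.

Suppose that $c_1^{GH}(X_\epsilon)\le1$, and approximate $X_\epsilon$ smoothly by nondegenerate domains. Proposition 1.4 gives orbits of index $n+1$ on their boundaries, whose actions tend to $c_1^{GH}(X_\epsilon)$. A subsequence converges to $\gamma$. A nondegenerate Reeb orbit satisfies
$$\operatorname{sign}\det(I-\Pi)=(-1)^{\operatorname{CZ}-n+1},$$
so these orbits have positive determinant. This contradicts the sign found for $\gamma$. ∎

### 5.3 The Ekeland–Hofer capacity

**Lemma 5.2.** For every $\epsilon>0$, we have $c_1^{EH}(X_\epsilon)\le1$.

*Proof.* Write $\mathbf z=(z_0,z)$, and let $\hat p$ be the point of the ball $\{r\le\frac14\}$ nearest to $p$. Put
$$K(\mathbf z,p)=\max\left\{\frac{Q_{\hat p}(\mathbf z)}{1+|\hat p|^2}-1,\ \ C\big(|\mathbf z|^2-C\big)\right\}.$$
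For large $C$ we have $K\le0$ on $X_\epsilon$, and the second term dominates for large $|\mathbf z|$. So $K$ is Lipschitz in $p$, with a constant $\ell$ independent of $\mathbf z$.

The function $K_R=K(\mathbf z,p/R)$ is nonpositive on the image of $X_\epsilon$ under the symplectic map $(p,q)\mapsto(Rp,q/R)$. By (1.1), it suffices to prove
$$c_1(K_R)\le c_R:=1+\frac{\ell^2}{4\pi R^2}$$
and let $R\to\infty$.

Take $N_+=1$, and let $\xi=\{x\in E^-\oplus E^0\oplus W\mid\mathcal A_{K_R}(x)\le c_R\}$. Split $V=V_1\oplus\mathbb R^3$ orthogonally, where $\mathbb R^3$ consists of the constant loops in the $p$ direction. For $v\in V_1$, $y\in\mathbb C^2$ and $s\ge0$, set
$$\Psi(v,y,s)=v+R\mu(y)+s\,(\pi^{-1/2},y)\,e^{2\pi it},$$
where the last term lies in the $\mathbf z$ coordinates.

*The image of $\Psi$ lies in $\xi$.* Put $J=\pi|y|^2$, $p_*=\widehat{\mu(y)}$, and $r=|p_*|=\min(J,\frac14)$. Since $rJ\ge r^2$ and $r^2\le\frac18$,
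$$Q_{p_*}(\pi^{-1/2},y)=1+(\tfrac98+r)J\ge(1+r^2)(1+J).$$
The form $Q_{p_*}$ is Hermitian and positive, so its integral splits over the Fourier modes. For the $\mathbf z$ component of $\Psi$, every mode therefore contributes a nonpositive amount to $a-\int Q_{p_*}/(1+r^2)$. Hence
$$a(\mathbf z)-\int K(\mathbf z,\mu(y))\,dt\le1 .$$

The component $\zeta=p+iq$ has no positive modes, and the mean of $p$ is $R\mu(y)$. Thus
$$\mathcal A_{K_R}(\Psi)\le1-\pi\|\zeta^-\|_{L^2}^2+\frac\ell R\|\zeta^-\|_{L^2}\le c_R .$$

*The intersection.* Given $h\in\Gamma$, consider the map
$$\big(P_Vh\Psi,\ \|h\Psi\|-1\big)\in V\times\mathbb R$$
on the box $\|v\|\le\rho$, $|y|\le\rho$, $0\le s\le\rho$, with $\rho$ large.

On the boundary of the box we have $h\Psi=\Psi$, because there either $a(\Psi)\le0$ or $\|\Psi\|$ is large. On that boundary, the linear homotopy to
$$\big(v,\ R\mu(y),\ s-1\big)$$
has no zero. Indeed, a zero would need $v=0$ and $y=0$, hence $s\in\{0,\rho\}$, and there the last coordinates of the two maps have the same strict sign.

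Restricted to the boundary sphere, the displayed map is an iterated suspension of the Hopf map $S^3\to S^2$. No such suspension is null-homotopic [Ha, Section 4.L]. So our map has a zero in the box, for every $N_-$.

Lemma 2.2 with $O=\emptyset$ now gives $\xi\cap h^{-1}(S^+)\ne\emptyset$. Hence $\operatorname{ind}_{EH}(\xi)\ge1$ and $c_1(K_R)\le c_R$. ∎

*Proof of Theorem 1.3.* For $n=6$, combine Lemmas 5.1 and 5.2.

For $n>6$, add a term $\epsilon|z'|^2$ to $F_\epsilon$, with $z'\in\mathbb C^{n-6}$. For small $\epsilon$, orbits of period at most $4$ have $z'=0$. The return map of $\gamma$ gains only small nontrivial rotations, which do not change the sign of $\det(I-\Pi)$. In Lemma 5.2, the new coordinates of $\Psi$ have only nonpositive modes, so they can only lower the action. Both lemmas therefore remain valid. ∎
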